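\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\la}{\langle}
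\newcommand{\ra}{\rangle}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\allowdisplaybreaks

\title[Blow-up for the Boltzmann equation under macroscopic bounds]{Blow-up under macroscopic bounds for the Boltzmann equation with very soft collision kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions to the Boltzmann equation without cut-off are known to stay bounded while their macroscopic quantities are under control, provided that $\gamma+2s>0$. We show that this fails on the other side of the threshold. In dimension three, for every $s\in(0,1)$ and $-2<\gamma<-2s$, we construct an isotropic collision kernel and space homogeneous solutions with Schwartz initial data that blow up in finite time. Their mass and pressure tensor are constant, and their entropy and all their moments are bounded. The kernel is comparable to the standard one and equals it for grazing collisions, but it is not a pure power of the relative speed. The mechanism is a self-sustained evaporative cooling.
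\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Boltzmann equation}

The state of a dilute gas is described by the density $f(t,x,v)\ge0$ of particles with position $x$ and velocity $v$, which solves
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=Q(f,f)\quad\text{in }(0,\infty)\times\R^3\times\R^3.
\end{equation}
With the usual abbreviations $f_*=f(v_*)$, $g'=g(v')$, and so on, the collision operator is
\[
Q(f,g)(v)=\int_{\R^3\times\Sp}(f_*'g'-f_*g)\,B(r,\theta)\d\sigma\d v_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac r2\,\sigma ,
\]
where $r=|v-v_*|$ and $\theta$ is the angle between $v-v_*$ and $\sigma$. The standard kernels without cut-off are
\begin{equation}\label{eq:standard}
B(r,\theta)=r^\gamma b(\theta),\qquad b(\theta)\asymp\theta^{-2-2s},\qquad \gamma>-3,\quad s\in(0,1).
\end{equation}
Inverse-power potentials correspond to $\gamma=1-4s$. One speaks of \emph{very soft potentials} when $\gamma+2s<0$.

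In this paper the kernel may also have a bounded part at large deviation angles:
\begin{equation}\label{eq:class}
B(r,\theta)=r^\gamma\big(b(\theta)+A(r,\theta)\big),\qquad 0\le A\in C^\infty\cap L^\infty,\qquad A=0\ \text{ for }\theta\notin[\tfrac\pi3,\tfrac{2\pi}3].
\end{equation}
Here $A$ is defined on $(0,\infty)\times[0,\pi]$. Such a kernel still satisfies $B\asymp r^\gamma\theta^{-2-2s}$. The equation keeps its conservation laws, its Galilean and rotational invariance, and the $H$-theorem.

\subsection{Regularity for the Boltzmann equation}

Desvillettes and Villani \cite{DeVi05} proved that uniformly smooth solutions converge to equilibrium, and suggested that the required smoothness should follow from bounds on the hydrodynamic fields. For $\gamma+2s\in[0,2]$, a theorem of this kind was obtained by Imbert and Silvestre \cite{ImSi22}, building on \cite{Sil16,IMS20}. It assumes that, for all $(t,x)$,
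\begin{equation}\label{eq:hydro}
0<m_0\le\int f\d v\le M_0,\qquad\int f|v|^2\d v\le E_0,\qquad\int f\log f\d v\le H_0 .
\end{equation}
The first step is Silvestre's $L^\infty$ estimate \cite{Sil16}. Ouyang and Silvestre \cite{OuSi24} extended it to weak solutions in bounded domains, and they state it for kernels that are only comparable to \eqref{eq:standard}, with $\gamma+2s>0$. For $\gamma\ge0$, Fern\'andez-Real, Ros-Oton, and Weidner \cite{FRW24} showed that the entropy can be dropped from the hypotheses of the $L^\infty$ estimate. In its place they assume a bound on a higher moment and a lower bound on the pressure tensor
\[
\mathbb P=\int f\,(v-\bar v)\otimes(v-\bar v)\d v ,
\]
where $\bar v$ is the mean velocity.

None of these results reaches the very soft potentials. That case is listed as an open problem in \cite{IMS20} and \cite{ImSi22}, and the latter singles out the $L^\infty$ estimate as the main obstacle:
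\[
\textit{Do macroscopic bounds prevent blow-up when $\gamma+2s<0$?}
\]
For space homogeneous solutions, the bounds \eqref{eq:hydro} are automatic. In that setting Imbert, Silvestre, and Villani \cite{ISV26}, following the work of Guillen and Silvestre \cite{GuSi25} on the Landau equation, ruled out blow-up for the inverse-power potentials. They prove that the Fisher information decreases, which requires a quantitative bound on $r|\partial_r\log B|$. This leaves open whether there is a regularity mechanism that depends only on the size of the kernel, as there is for $\gamma+2s>0$.

\subsection{Our results}

We show that there is none: in the class \eqref{eq:class}, the answer to the question above is negative. Our solutions do not depend on $x$, so they are in particular periodic solutions of \eqref{eq:B}.

\begin{definition}\label{def:sol}
Let $-2<\gamma<0$. A \emph{weak solution} is a function $f(t,v)\ge0$, weakly continuous in $t$ with values in $L^1(\R^3)$ and with bounded energy and entropy, such that
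\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\int f\varphi=\iint_{|v_*|\le|v|}ff_*\int_{\Sp}B\,(\varphi'+\varphi_*'-\varphi-\varphi_*)\d\sigma\d v_*\d v\qquad\text{for all }\varphi\in C_b^2(\R^3).
\end{equation}
The integral in $\sigma$ is taken over the azimuth first, and is bounded by $Cr^{\gamma+2}\|D^2\varphi\|_\infty$. A \emph{classical solution on $[0,t_1]$} is a pointwise solution of $\partial_tf=Q(f,f)$ which is $C^1$ in $t$ and $C^2$ in $v$, and for which $\la v\ra^4(|f|+|D_v^2f|)$ is bounded on $[0,t_1]\times\R^3$. Here $\la v\ra=(1+|v|^2)^{1/2}$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $s\in(0,1)$, $-2<\gamma<-2s$, and $\alpha\in(0,1)$, and let $b$ be as in \eqref{eq:standard}. There is a kernel of the form \eqref{eq:class}, with $A(\sqrt2\,r,\theta)=A(r,\theta)$, for which the following holds.

Given a radial Schwartz function $F\ge0$ and $\eta>0$, there are a radial Schwartz function $f_0>0$ with $\int|f_0-F|\la v\ra^2\le\eta$, a radial weak solution $f$ on $[0,\infty)$ with $f(0)=f_0$, and a time $t_*\in(0,\eta]$ such that:
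\begin{itemize}
\item[(i)] The mass, the mean velocity, and the pressure tensor of $f$ are constant, and the pressure tensor is a positive multiple of the identity. The entropy and all the moments of $f$ are bounded on $[0,t_*]$.
\item[(ii)] The solution is bounded for small times. There is a nondecreasing sequence $t_n\to t_*$ such that, for all large $n$,
\begin{equation}\label{eq:conc}
\int_{|v|\le R_n}f(t_n,v)\d v\ge R_n^\alpha,\qquad R_n=2^{-n/2}.
\end{equation}
In particular, $\sup_{t<t_*}\|f(t)\|_{L^p}=\infty$ for every $p\in(\frac3{3-\alpha},\infty]$.
\item[(iii)] Any classical solution with datum $f_0$, radial or not, coincides with $f$. Hence there is no classical solution on $[0,t_*]$.
\end{itemize}
\end{theorem}

By (i), every macroscopic hypothesis of \cite{ImSi22} and \cite{FRW24} holds up to the singularity.

Within the class \eqref{eq:class}, the threshold $\gamma+2s=0$ for the conditional $L^\infty$ estimate is therefore sharp for every $s$. Indeed, $A$ contributes at most $C\|f\|_\infty(f*|\cdot|^\gamma)$ to $Q(f,f)$; see Step~3 of the proof of Theorem~\ref{thm:main}. This is also the size of the lower order term in \cite{Sil16}, so the argument given there is not affected by $A$ when $\gamma+2s>0$.

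Theorem~\ref{thm:main} covers the physical exponents $\gamma=1-4s$ for $\frac12<s<\frac34$. To our knowledge, it is the first example of finite-time blow-up for the space homogeneous Boltzmann equation of a classical gas in three dimensions.

\begin{remark}
The function $A$ is large and oscillates in $\log r$. In view of \cite{ISV26}, no homogeneous example exists for the inverse-power kernels themselves, and their conditional regularity in the inhomogeneous case remains open. Theorem~\ref{thm:main} shows that a proof would have to use finer information on the kernel than its two-sided bounds and its grazing part. We do not treat $\gamma\le-2$, and we do not study the higher regularity of $f$ before it becomes unbounded.
\end{remark}

\subsection{Strategy of the proof}

The solution consists of a narrow Maxwellian, the \emph{core}, surrounded by thin spherical \emph{shells} of radii $R_j=2^{-j/2}$. We call $j$ the \emph{level} of the shell. The shells are much larger than the core, so the relative speed of a shell particle and a core particle is close to $R_j$. The small difference measures one component of the velocity of the core particle, and the kernel is designed to respond to it.

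\subsubsection{Cooling} One part of the kernel acts only when this difference exceeds $\eps R_j$. Through it, the shell ejects particles from the far tail of the core. The core thermalizes again, and its temperature is halved at the cost of a very small fraction of its mass.

To go on, the core needs a smaller shell. A second part of the kernel scatters a shell particle and a core particle at a right angle, which turns them into two particles of level $j+1$. These collide more often, by a factor $2^{|\gamma|/2}$. Since this factor is less than $2$, the doubling is enough to sustain an accelerating cascade. The cascade cannot run ahead of the cooling: while the core is too hot for a given shell, the particles of that shell are used up in evaporation before they can split.

\subsubsection{Control of the errors} We prove that, after one halving of the temperature, the rescaled solution is back in the set where it started (Proposition~\ref{prop:step}). Inside the core the oscillating kernel acts very quickly, and we only use that it decreases a localized relative entropy. Outside the core we use weights adapted to the shells. The condition $\gamma+2s<0$ makes the heating by the particles left behind at larger scales summable over those scales.

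\subsubsection{Related results} Evaporative cooling is a laboratory technique for trapped gases, proposed by Hess \cite{Hes86}. The idea of designing a nonlinearity that reproduces a configuration at smaller and smaller scales is taken from Tao's work on an averaged Navier--Stokes equation \cite{Tao16}; see also the dyadic model in \cite{KaPa05}.

Homogeneous blow-up is known for the bosonic Nordheim equation \cite{EsVe15}, and for a modified Landau equation that does not conserve mass \cite{Che23}. For the inhomogeneous Landau and Boltzmann equations with very hard potentials, singularities were recently constructed in \cite{BCG26,JSW26,NC26}. Those of \cite{BCG26,JSW26} are built on Euler implosions, so their macroscopic quantities diverge. Obstructions to that mechanism in the physical range are given in \cite{GHS26}.

\subsection{Outline}
Section~\ref{sec:prelim} defines the kernel and the set of functions that the evolution reproduces. Section~\ref{sec:aux} estimates the different kinds of collisions. In Section~\ref{sec:therm} we show that the core remains almost Maxwellian, and in Section~\ref{sec:cool} that it cools. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}.

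\section{Preliminaries}\label{sec:prelim}

From now on $-2<\gamma<-2s$. Replacing $b(\theta)$ by $(b(\theta)+b(\pi-\theta))\1_{\theta\le\pi/2}$ does not change $Q(f,f)$, so we assume that $b$ is supported in $(0,\pi/2]$. We identify radial functions with functions of the speed.

\subsection{Truncation and change of variables}

Given $K,r_0>0$, we truncate \eqref{eq:class} by replacing $b$ with $\min\{b,K\}$ and $r^\gamma$ with $\beta(r)=\max\{r,r_0\}^\gamma$. The resulting kernel is bounded. Consider a bounded radial datum with finite moments which is bounded below by a Gaussian. The homogeneous equation then has a unique global solution, which keeps these properties on bounded time intervals; see \cite{Ark72,CIP94}. We call it a \emph{truncated solution}. It satisfies $|\log f|\le C\la v\ra^2$ locally in time, which justifies the entropy computations below. Our estimates will not depend on the truncation.

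For fixed $v_*$, the vector $v'-v_*$ has length $r\cos\frac\theta2$ and makes an angle $\frac\theta2$ with $v-v_*$. Polar coordinates around $v_*$ give, as in the cancellation lemma of \cite{ADVW00}, that the adjoint in $v$ of
\[
\cL\varphi(v,v_*)=\beta(r)\int_{\Sp}b\,(\varphi'-\varphi)\d\sigma
\]
is
\begin{equation}\label{eq:adj}
\cL^*\varphi(v,v_*)=\int_{\Sp}b\,\Big[\frac{\beta(r/\cos\frac\theta2)}{\cos^3\frac\theta2}\,\varphi\big(v+r\tan\tfrac\theta2\,e\big)-\beta(r)\varphi(v)\Big]\d\sigma .
\end{equation}
Here $e\perp v-v_*$ is the unit vector that gives the azimuth of $\sigma$. Taylor's formula for $\theta\le1/\la r\ra$ yields
\begin{equation}\label{eq:Lstar}
|\cL^*1|\le Cr^\gamma,\qquad|\cL^*\varphi|\le C\|\varphi\|_{C^2}\,r^\gamma\la r\ra^{2s}.
\end{equation}
Moreover, if $0\le p<2$ and $|D^i\varphi|\le\la v\ra^{-p-i}$ for $i=0,1,2$, then
\begin{equation}\label{eq:L}
|\cL\varphi|\le C\la v\ra^{-p}r^\gamma\la r\ra^{2s}.
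\end{equation}
To see this, use Taylor's formula for $\theta\le\la v\ra/r$. For larger angles, the only term that is not immediately controlled is $\varphi'$ on $\{|v'|\le|v|/2\}$. On that set $b\le C(r/\la v\ra)^{2+2s}$, and the integral of $\la v'\ra^{-p}\d\sigma$ over it is at most $C\la v\ra^{2-p}r^{-2}$.

In \eqref{eq:weak} we write $a=|v|$ and $a_*=|v_*|\le a$, and we call $v$ the \emph{fast} particle and $v_*$ the \emph{slow} particle. If $f$ is radial, their directions are independent and uniformly distributed. Given $a$ and $a_*$, each of $r$ and $|v+v_*|$ then has density $r/(2aa_*)$ on $[a-a_*,a+a_*]$. Consequently,
\begin{equation}\label{eq:avg}
\text{the averages of $r^{-p}$ and $|v+v_*|^{-p}$ are at most $C_pa^{-p}$,}\qquad0\le p<2 .
\end{equation}

\subsection{The collision kernel}

Let
\[
\ell=2^{-1/2},\qquad R_j=\ell^j\quad(j\in\Z),\qquad\omega=\ell^\gamma\in(1,2),\qquad q=(2/\omega)^{1/3}>1,
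\]
and fix
\[
\kappa=10^{-9},\qquad\mu=10^{-11}\min\{|\gamma+2s|,\,2+\gamma,\,\alpha\}.
\]
We have $(1-\mu)q\ge1+\mu$ and $2^\mu\le q^{1/2}$. Choose $\tau_1,u_*,\tau_*>0$ and an integer $j_1\ge1$ with
\begin{equation}\label{eq:const}
1-e^{-\tau_1}>q^{-1/2},\qquad u_*=\frac{e^{-2\tau_1}}{200\,\tau_1},\qquad\tau_*=2+\frac{50}{u_*},\qquad e^{-2\omega^{-j_1}\tau_*}\ge q^{-1/2}.
\end{equation}

Four more parameters will be chosen, in this order: $N$ large, $\delta$ small, $\eps$ small, and $\lambda\in(0,1)$ small. Constants $C,c>0$ do not depend on them unless a subscript says so. We write $o(1)$ for a quantity that tends to zero as $\eps\to0$ with $N$ and $\delta$ fixed, uniformly in everything else. Set
\[
I=e^{3N/2},\qquad T_0=\frac{\eps^2}{2N},\qquad\vr=\eps^{3/5},\qquad\Lambda=(\log\eps)^2 .
\]
We only use values of $\eps$ for which $\vr=1.2R_J$ with $J\in\mathbb N$. The \emph{offset} of a speed $r$ from level $j$ is
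\[
x_j(r)=\frac{r-R_j}{\eps R_j}.
\]

All cut-off functions below are smooth and take values in $[0,1]$. Let $\xi_0(x)$ equal $1$ for $|x|\le10^{-4}$ and vanish for $|x|\ge2\cdot10^{-4}$. Let $\xi_1(x)$ equal $1$ for $1.001\le|x|\le2/\vr$ and vanish unless $1\le|x|\le3/\vr$. Let $\pi_0(\theta)$ be a fixed smooth probability density on $\Sp$, supported where $\sin\frac\theta2\in[0.59,0.61]$. For $r$ near $1$, let $\pi_1(r,\theta)\le C\eps^{-2}$ be a probability density on $\Sp$, smooth in $(r,\theta)$ and supported where $|\sqrt2\,r\sin\frac\theta2-1|\le\eps^2$. We define the \emph{thermalizing}, \emph{evaporating}, and \emph{splitting} kernels
\begin{align*}
B_{\rm th}&=\eps^{4|\gamma|/5}\,r^\gamma\,\pi_0(\theta),\\
B_{\rm ev}&=I\sum_{j\in\Z}\omega^j\,\xi_1(x_j(r))\,\pi_0(\theta),\\
B_{\rm sp}&=\sum_{j\in\Z}\omega^j\,\xi_0(x_j(r))\sech\big(N^{1/4}x_j(r)\big)\,\pi_1(r/R_j,\theta),
\end{align*}
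and we put
\begin{equation}\label{eq:kernel}
B=\lambda r^\gamma b+B_1,\qquad B_1=B_{\rm th}+B_{\rm ev}+B_{\rm sp}.
\end{equation}
Then $B_1\le\eps^{-3}r^\gamma$ and $B(\ell r,\theta)=\omega B(r,\theta)$, and $B/\lambda$ has the form required in Theorem~\ref{thm:main}. If $f$ is a truncated solution and $\tilde m>0$, then so is
\begin{equation}\label{eq:scaling}
\tilde m^{-1}\ell^3f\big(\tau+t/(\tilde m\omega),\,\ell v\big),
\end{equation}
with $r_0$ replaced by $r_0/\ell$.

\subsection{Admissible functions}

We use three families of cut-offs.
\begin{itemize}
\item $\chi$ equals $1$ on $[0,\vr]$ and vanishes on $[1.1\vr,\infty)$.
\item $\zeta_j(a)=\zeta(a/R_j)$, where $\zeta$ equals $1$ on $[0.98,1.02]$ and is supported in $[0.97,1.03]$.
\item $g_j(a)=g(x_j(a))$ for $j\le1$, where $g(x)$ equals $1$ for $|x|\le10^{-3}$ and vanishes for $|x|\ge2\cdot10^{-3}$. For $j\ge2$ we set $g_j=0$. We write $z_j=\zeta_j-g_j$.
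\end{itemize}
The supports of $\chi$ and $\zeta_j$ are disjoint for $j<J$. Let $J_1$ be the least integer with $\omega^{J_1}\ge\Lambda^2$. For $p\in\{\frac32,\frac74\}$, define the weights
\begin{gather*}
V_p=(1-\chi)\,\vr^2\Big(\frac{\vr}{|v|}\Big)^p\Big(1+20\sum_{j<J}\zeta_j\Big),\qquad W=\chi|v|^2+V_{7/4},\\
\chi_1=\chi+(1-\chi)\Big(\frac{\vr}{|v|}\Big)^{7/4},\qquad w_j=2^{2\mu j}\omega^{\min\{j_+,J_1\}},\qquad\psi(x)=\xi_0(x)\,e^{-\sqrt{N^{1/2}x^2+1/N}} .
\end{gather*}
For small $\eps$ we have $w_j\le\eps^{-3\mu}$ for all $j\le J$.

The mass, energy, and temperature of the core, and the associated Maxwellian, are
\[
m=\int\chi f,\qquad E=\int Wf,\qquad T=\frac E{3m},\qquad M(v)=\frac{m\,e^{-|v|^2/2T}}{(2\pi T)^{3/2}} .
\]
With $H(f|M)=f\log(f/M)-f+M\ge0$, the distance of the core from equilibrium is measured by
\begin{equation}\label{eq:H}
\cH=\int\se+\int(1-\chi)M,\qquad\se=\chi H(f|M)+\frac{V_{7/4}\,f}{2T}.
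\end{equation}
Regard the right-hand side of \eqref{eq:H} as a function of the mass $m'$ and the temperature $T'$ of the Maxwellian. It equals
\[
\int\chi f\log f-m\log m'+\tfrac32m\log(2\pi T')+\frac E{2T'}-m+m',
\]
and so it is minimal at $(m',T')=(m,T)$. Hence, along a truncated solution,
\begin{equation}\label{eq:dH}
\dot\cH=\int Q(f,f)\,\Psi,\qquad\Psi=\chi\log\frac f{M(0)}+\frac W{2T},\qquad f\Psi=\se+\chi(f-M).
\end{equation}

The mass of the shell of level $j\le0$ is measured by
\[
c_j=\int\psi(x_j(|v|))\,f,\qquad u_j=N(\omega/2)^jc_j .
\]
All other particles are controlled by
\begin{gather*}
Y=\eps^{-2}\int V_{3/2}f,\qquad Z=\sum_{j<J}w_j\int z_jf,\qquad G=\int g_1f,\\
U=\int(1-\chi)|v|^{-4\mu}f,\qquad S=\int\chi_1f\log f .
\end{gather*}

\begin{definition}\label{def:adm}
A radial function $f\ge0$ is \emph{admissible} if $m=1$,
\[
|T-T_0|\le\frac{T_0}{100},\quad\cH\le\delta,\quad Y\le1,\quad Z+G\le e^{-\kappa N},\quad U\le\frac2\mu,\quad S\le\Lambda^2,
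\]
and $u_j\ge u_*q^{-j}$ for $-j_1\le j\le-1$.
\end{definition}

Theorem~\ref{thm:main} will follow by iterating the next statement.

\begin{proposition}\label{prop:step}
One can choose $N,\delta,\eps,\lambda$ so that the following holds. Let $f$ be a truncated solution for the kernel \eqref{eq:kernel}, with $r_0\le\eps^2$, and let $f(0)$ be admissible. Then there are $\tau\le\tau_*$ and $\tilde m\in[2^{-\mu},2^\mu]$ such that $\tilde m^{-1}\ell^3f(\tau,\ell\,\cdot)$ is admissible.
\end{proposition}

\subsection{Standing assumptions}

Until Proposition~\ref{prop:step} is proved, $f$ is as in its statement. We let $\tau\le\tau_*$ be the largest time such that
\begin{equation}\label{eq:boot}
\begin{gathered}
2^{-\mu}\le m\le2^\mu,\qquad T_0/2\le T\le1.1\,T_0,\qquad\cH\le\sqrt\delta,\\
Y\le2,\qquad Z\le2e^{-\kappa N},\qquad U\le4/\mu,\qquad S\le2\Lambda^2
\end{gathered}
\end{equation}
on $[0,\tau]$. All statements in Sections~\ref{sec:aux}--\ref{sec:cool} refer to this interval.

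The bounds on $m$, $U$, $E$, and $Y$ give $\int\la v\ra^{-4\mu}f\le C$ and $\int(W+V_{3/2})f\le C\eps^2$. Since $\vr^{7/2}=\eps^{21/10}$, it follows that
\begin{equation}\label{eq:mass}
\int_{|v|\le a}f\le C\la a\ra^{4\mu},\qquad\int_{\vr/200\le|v|\le a}f\le C\big(a/\eps^{1/15}\big)^{3/2}.
\end{equation}
Next, recall Young's inequality
\begin{equation}\label{eq:young}
(f-M)\phi\le H(f|M)+M(e^\phi-1-\phi).
\end{equation}
With $\phi=\pm\delta^{1/4}(1+|v|^2/T)$ it gives, for $\delta$ small,
\begin{equation}\label{eq:ckp}
\int\Big(1+\frac{|v|^2}T\Big)|\chi f-M|+\frac1T\int V_{7/4}f\le C\delta^{1/4}\le e^{-5N}.
\end{equation}
Therefore, for $0<y\le2$,
\begin{equation}\label{eq:tail}
\int_{y\eps\le|v|\le\vr}f+\frac1T\int_{|v|\ge y\eps}Wf\le CN^2e^{-y^2NT_0/T}+e^{-5N}.
\end{equation}
With $\phi=|v|^2/4T$, \eqref{eq:young} gives
\begin{equation}\label{eq:halo}
\se\ge\frac{Wf}{4T}-Me^{|v|^2/4T}.
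\end{equation}

\section{Auxiliary lemmas}\label{sec:aux}

In \eqref{eq:weak}, the measure $Bff_*\d\sigma\d v_*\d v$ on $\{a_*\le a\}$ counts collisions per unit time. The \emph{rate} of a family of collisions is its measure, and its \emph{number} is the integral of the rate over $[0,\tau]$.

A collision is \emph{internal} if $a^2+a_*^2\le\vr^2$, and \emph{external} otherwise. Internal collisions do not change $m,E,Y,Z,G,U$, or $c_j$, because the corresponding weights are collision invariants on $\{|v|\le\vr\}$. By the $H$-theorem, they do not increase $\cH$ or $S$.

An external collision of $B_{\rm ev}$ or $B_{\rm sp}$ with $a_*\le a/100$ is called a \emph{hit}. Its level is the index $j$ of the term of the kernel that produces it. The other external collisions of $B_1$ are called \emph{stray}. We first show that only the hits matter.

\begin{lemma}\label{lem:stray}
The rate of stray collisions is at most $\eps^{|\gamma|/10}$. Moreover, if $\overline W=W+V_{3/2}$, the integral of $\overline W+\overline W_*+\overline W{}'+\overline W{}'_*$ over the stray collisions is $o(\eps^2)$.
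\end{lemma}

\begin{proof}
We have $a\ge\vr/2$ and $\overline W\le C\vr^2\min\{1,\vr/|v|\}^{3/2}$. The outgoing velocities lie at distances $r\sin\frac\theta2$ and $r\cos\frac\theta2$ from $v_*$. If $a_*\le a/100$ or $r\le a_*/2$, both outgoing speeds are thus at least $a/200$. Otherwise $r\ge a/200$. Then each outgoing velocity ranges over a sphere of radius at least $ca$, and for fixed $\theta\in[\frac\pi3,\frac{2\pi}3]$ over a circle of radius at least $ca$. In all cases, the average of $\overline W{}'+\overline W{}_*'$ is at most $C\vr^2(\vr/a)^{3/2}\le C\overline W(v)$ with respect to $\pi_0$, and at most $C\vr^3/a$ over the azimuth alone.

For $B_{\rm th}$, the rate per pair is at most $C\eps^{4|\gamma|/5}a^\gamma$ by \eqref{eq:avg}. By \eqref{eq:mass}, the total rate is at most $C\eps^{4|\gamma|/5}\vr^\gamma=C\eps^{|\gamma|/5}$. The weighted integral is at most $C\eps^{|\gamma|/5}\int\overline Wf=o(\eps^2)$.

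For $B_{\rm ev}+B_{\rm sp}$ we have $a_*>a/100$. The $j$th term is supported where $|r/R_j-1|\le3\eps^{2/5}$. Since $\gamma>-2$, the rate per pair is at most
\[
\frac{CI\eps^{2/5}}{a^2}\sum_{R_j\le3a}R_j^{\gamma+2}\le CI\eps^{2/5}a^\gamma .
\]
The weights of the incoming particles are at most $C\vr^3/a$ as well. We sum over dyadic values of $a$. We use the second bound of \eqref{eq:mass} for both particles when $a\le\eps^{1/15}$, and the first one otherwise. Both sums are dominated by the term $a\approx\eps^{1/15}$. The total rate is at most $CI\eps^{2/5+\gamma/15}\le CI\eps^{4/15}$, and the weighted integral is at most
\[
CI\eps^{2/5}\vr^3\eps^{(\gamma-1)/15}=CI\eps^{2+(2+\gamma)/15}=o(\eps^2).\qedhere
\]
\end{proof}

The next lemma is the only place in the proof of Proposition~\ref{prop:step} where $\gamma+2s<0$ is used.

\begin{lemma}\label{lem:singular}
If $\lambda$ is small enough, depending on $N$ and $\eps$, the kernel $\lambda r^\gamma b$ contributes at most $\eps^3$ in absolute value to the time derivatives of $m,E,Y,Z,G,U$, and $c_j$, $-J\le j\le0$. Its contributions to $\dot\cH$ and $\dot S$ are bounded above by $\eps^3$.
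\end{lemma}

\begin{proof}
Since $4\mu\le|\gamma+2s|$, \eqref{eq:avg} shows that
\begin{equation}\label{eq:far}
\text{the average of $r^\gamma\la r\ra^{2s}$ is at most $C_\eps\la v_*\ra^{-4\mu}$}\quad\text{if }\max\{|v|,|v_*|\}\ge\vr/10,
\end{equation}
whichever of the two particles is faster. The weights of the linear functionals satisfy $|D^i\varphi|\le C_\eps\la v\ra^{-4\mu-i}$, and only external collisions contribute to them. By \eqref{eq:L} and \eqref{eq:far}, the contribution is at most $\lambda C_\eps(\int\la v\ra^{-4\mu}f)^2\le\lambda C_\eps$.

It remains to treat the test functions $\varphi\log f$ with $\varphi\in\{\chi,\chi_1\}$. Let $\Theta$ be a cut-off function of $|v|^2+|v_*|^2$ which vanishes below $\vr^2/2$ and equals $1$ above $\vr^2$. The kernel multiplied by $1-\Theta$ gives a nonpositive contribution, by the $H$-theorem. For the remaining part we use $f\log f'\le f\log f+f'-f$ and obtain
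\[
\iint\Theta ff_*\,\cL(\varphi\log f)\le\iint\Theta f_*\,(f\log f-f)\,\cL\varphi+\iint f_*\,\varphi f\,\cL^*\big[\Theta(\cdot,v_*)\big].
\]
Both integrands vanish when $|v|,|v_*|\le\vr/10$. By \eqref{eq:Lstar}, \eqref{eq:L} with $p=7/4$, and \eqref{eq:far}, the right-hand side is at most $C_\eps\int\chi_1f(1+|\log f|)$. Now
\begin{equation}\label{eq:sqrt}
\int\chi_1f(\log f)_-\le\int\chi_1\sqrt f\le\Big(\int\la v\ra^{-4\mu}f\Big)^{1/2}\Big(\int\chi_1^2\la v\ra^{4\mu}\Big)^{1/2}\le C,
\end{equation}
and $S\le2\Lambda^2$. The contribution is therefore at most $\lambda C_\eps$.
\end{proof}

We fix $\lambda$ accordingly. The weights of $m,Z,G,U,c_j$ are at most $\eps^{-3\mu}$. Stray collisions and the singular kernel therefore contribute $o(1)$ to the derivatives of these quantities and of $Y$, and $o(\eps^2)$ to $\dot E$. We use this below without comment.

\begin{lemma}\label{lem:geom}
A hit of level $j$ has $j<J$ and $a\in[0.98R_j,1.02R_j]$, and both outgoing speeds are at least $R_j/2$. Moreover:
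\begin{itemize}
\item[(i)] After an evaporating hit, the outgoing speeds are outside the support of every $\zeta_i$.
\item[(ii)] After a splitting hit, they are outside the support of $\zeta_i$ for $i\ne j+1$. Their offsets from level $j+1$ are $0$ and $2x_j(r)$, up to errors of size at most $a_*/(\eps R_{j+1})+C\eps$. In particular, $g_{j+1}=1$ at both speeds if $j\le0$ and $a_*\le10^{-4}\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $r=R_j(1+o(1))$ and $|r-a|\le a/100$, which locates $a$. If $j\ge J$, the collision would be internal. The outgoing speeds differ from $r\sin\frac\theta2$ and $r\cos\frac\theta2$ by at most $a_*\le0.011R_j$. On the support of $\pi_0$ they lie in $[0.57,0.63]R_j$ and $[0.78,0.82]R_j$, which gives (i). On the support of $\pi_1$ we have $r\sin\frac\theta2=R_{j+1}(1+O(\eps^2))$. Since $r^2=2R_{j+1}^2(1+\eps x_j(r))^2$, it follows that $r\cos\frac\theta2=R_{j+1}(1+2\eps x_j(r)+O(\eps^2))$. This gives (ii).
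\end{proof}

Let $k_j(a)$ and $n_j(a)$ be the rates at which one fast particle of speed $a$ makes evaporating and splitting hits of level $j$. They are the integrals of the corresponding term of the kernel against $f_*\d\sigma\d v_*$ over $\{a_*\le a/100\}$. For $j<J$ we set
\[
\sh_j=\int(k_j+n_j)f,\qquad\sn_j=\int n_jf,\qquad\sk_j=\int g_jk_jf,\qquad\si_j=\int z_j(k_j+n_j)f .
\]
The hits counted by $\si_j$ are called \emph{irregular}; their fast particle is misplaced, or its level is too high. Since $n_1\le C$,
\begin{equation}\label{eq:split}
\sh_j\le\si_j+\sk_j+\sn_j\quad(j\le0),\qquad\sh_1\le\si_1+\sk_1+CG,\qquad\sh_j=\si_j\quad(j\ge2).
\end{equation}
By \eqref{eq:mass}, we also have
\begin{equation}\label{eq:crude}
\omega^j\int\zeta_jf\le C\omega^{j/2},\qquad\sn_j\le C\omega^{j/2},\qquad\sh_j\le CI\omega^{j/2}\qquad\text{for }j\le1 .
\end{equation}

The next lemma says that evaporation is off at the levels $j\le-1$ and dominates at the levels $j\ge1$. At level $0$, it is switched off as the core cools.

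\begin{lemma}\label{lem:rates}
\begin{itemize}
\item[(i)] The total rate of hits with level $j\le1$ and $a_*>\vr$ is $o(1)$.
\item[(ii)] We have $\sum_{j\le-1}\sk_j\le e^{-2\kappa N}$. If $T\le T_0/1.6$, then also $\sk_0\le e^{-2\kappa N}$. The total rate of splitting hits with level $j\le0$ and $a_*>10^{-4}\eps$ is at most $e^{-2\kappa N}$.
\item[(iii)] Let $1\le j<J$. Then $k_j(a)\ge e^{0.4N}\omega^j$ if $|x_j(a)|\le11$, and $n_j(a)\le k_j(a)/1000$ for every $a$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The rate per pair is at most $CI\omega^j\min\{1,\eps^{2/5}R_j/a_*\}$. By \eqref{eq:mass}, the particles with $\vr\le a_*\le\eps^{1/5}$ have mass at most $C\eps^{1/5}$. So the rate is $o(1)$ for each fixed $j$, and we can sum over $j$ thanks to \eqref{eq:crude}.

(ii) An evaporating hit with $g_j(a)>0$ requires $a_*\ge0.998\,\eps R_j$. We apply (i), \eqref{eq:crude}, and \eqref{eq:tail}, with $y=0.998\sqrt2$ for $j\le-1$ and $y=0.998$ for $j=0$. In both cases $y^2T_0/T\ge1.59$, while $I=e^{1.5N}$. For the last claim take $y=10^{-4}$.

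(iii) By \eqref{eq:ckp} and $T\ge T_0/2$, the particles with $1.005\,\eps R_1\le a_*\le\eps$ have mass at least $e^{-1.02N}$. For such a partner, with probability at least $10^{-3}$, the difference $r-a$ has the sign of $x_j(a)$ and absolute value at least $1.001\,\eps R_j$. If $|x_j(a)|\le11$, then $1.001\le|x_j(r)|\le11+1/R_j\le2/\vr$ on this event. Hence $k_j(a)\ge10^{-3}Ie^{-1.02N}\omega^j$, which gives the first claim.

Partners with $a_*<10\,\eps R_j$ contribute at most $2\omega^j$ to $n_j(a)$, and they contribute only if $|x_j(a)|\le11$. Now let $a_*\ge10\,\eps R_j$. If the range of $x_j(r)$ meets the support of $\xi_0$, then it contains $[2,3]$ or $[-3,-2]$. Such a partner contributes at least $I$ times more to $k_j(a)$ than to $n_j(a)$. Altogether, $n_j\le(2e^{-0.4N}+I^{-1})k_j$.
\end{proof}

We can now control the particles that are neither in the core nor in the shells.

\begin{lemma}\label{lem:weight}
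Let $(\varphi,p)$ be $(V_{3/2},\frac32)$ or $(W,\frac74)$, and let $P_j=\vr^2(\vr/R_j)^p$. In every hit of level $j$ we have $|\varphi'+\varphi_*'-\varphi|\le300P_j$. If $1\le j<J$, the integral of $\varphi'+\varphi_*'-\varphi$ over the hits of level $j$ is at most $-5P_j\sh_j$. Moreover, $Y\le1+o(1)$.
\end{lemma}

\begin{proof}
We have $\varphi\le2\vr^2(\vr/|v|)^p(1+20\sum_i\zeta_i)$. By Lemma~\ref{lem:geom}, the fast particle has weight between $20P_j$ and $22P_j$. The two outgoing particles have total weight at most $14P_j$ after an evaporating hit, and at most $300P_j$ after a splitting hit. By Lemma~\ref{lem:rates}(iii), $-6k_j+280n_j\le-5(k_j+n_j)$ for $j\ge1$. This proves the first two claims.

In particular, the hits of level $j\ge1$ do not increase $Y$. By \eqref{eq:crude}, those of level $j\le0$ contribute at most $CI\vr^{7/2}\eps^{-2}=o(1)$ to $\dot Y$.
\end{proof}

\begin{lemma}\label{lem:Z}
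We have $G\le2e^{-\kappa N}$, $Z\le e^{-\kappa N}+Ce^{-2\kappa N}$, and
\begin{equation}\label{eq:irr}
\sum_{j<J}w_j\int_0^\tau\si_j\d t\le3e^{-\kappa N},\qquad\sum_{j<J}\int_0^\tau\si_j\d t\le Ce^{-\kappa N/2}.
\end{equation}
Moreover, for $0\le t\le\tau$,
\begin{equation}\label{eq:balance}
\Big|\int_t^\tau(2\sn_0-\sk_1)\d t'\Big|\le Ce^{-\kappa N}.
\end{equation}
\end{lemma}

\begin{proof}
Among the hits, only the splitting hits of level $0$ send particles into the support of $g_1$. A particle in this support can be the slow particle only in hits of negative level, and these are covered by Lemma~\ref{lem:rates}(i). Thus, Lemmas~\ref{lem:geom} and \ref{lem:rates} give
\[
2\sn_0-\sk_1-CG-Ce^{-2\kappa N}\le\dot G\le2\sn_0-\sk_1+o(1).
\]
Since $\sn_0\le C$ and $\sk_1\ge e^{0.4N}G$, we obtain $G\le G(0)+Ce^{-0.4N}$ and $\int_0^\tau G\le Ce^{-0.4N}$. Then \eqref{eq:balance} follows by integration.

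Next we consider $Z$. A hit of level $j$ removes at least the weight $w_jz_j(a)$. An evaporating hit adds nothing. A splitting hit adds at most $2w_{j+1}\le6w_j$, and it adds nothing if $j\le0$ and $a_*\le10^{-4}\eps$. For $j\ge1$ we write $n_j=z_jn_j+g_jn_j$ and use Lemma~\ref{lem:rates}(iii) for the first term. For $j\le0$ we use Lemma~\ref{lem:rates}(ii). We find
\[
\dot Z\le-\frac12\sum_{j<J}w_j\si_j+CG+Ce^{-2\kappa N}.
\]
This gives the bound on $Z$ and the first bound in \eqref{eq:irr}.

For the second one, define $j_2$ by $\omega^{j_2}=e^{4N}$. The levels $j<-j_2$ contribute at most $CIe^{-2N}$, by \eqref{eq:crude}. For $j\ge-j_2$ we have $1/w_j\le e^{16\mu N/|\gamma|}\le e^{\kappa N/2}$.
\end{proof}

\section{Proof of thermalization}\label{sec:therm}

In this section we show that the core stays close to a Maxwellian. Let $\nu(v_*)$ be the rate at which one slow particle is removed by hits of level $j\le J_1$. Let $\nu^\sharp(v_*)$ be the corresponding rate for the levels $j>J_1$.

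\begin{proposition}\label{prop:therm}
For $0\le t\le\tau$ we have
\begin{equation}\label{eq:Hbound}
\cH(t)\le\delta\exp\Big(CIe^{-\kappa N}-\frac I8\int_0^tc_0\d t'\Big)+o(1).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
\int_0^\tau\Big|\dot E+\int\nu Wf\Big|\d t\le e^{-N}T_0 .
\end{equation}
\end{proposition}

We begin with three properties of $\nu$:
\begin{equation}\label{eq:nu}
\nu\le CI,\qquad\int\nu\Big(1+\frac{|v|^2}T\Big)M\le CIe^{-\kappa N},\qquad\nu\ge\frac{Ic_0}4\quad\text{for }2\eps\le|v|\le\sqrt\eps .
\end{equation}
Since $\omega^j\le w_j$ for $j\le J_1$, irregular hits contribute at most $2IZ$ to $\nu$. By \eqref{eq:crude}, the other splitting hits contribute at most $C$. The other evaporating hits contribute at most $CI$, and only for $|v|\ge0.998\,\eps R_1$. This proves the first two bounds. For the third, take a fast particle counted by $c_0$ and a partner with $2\eps\le a_*\le\sqrt\eps$. Then $\xi_1(x_0(r))=1$ with probability at least $1/4$.

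We have no pointwise bound on $f$. The following lemma allows us to replace $|\log f|$ by $\Lambda$ in external collisions.

\begin{lemma}\label{lem:log}
Let $\Phi_+=\chi_1(\log f-\Lambda)_+$ and $\Phi_-=\chi_1(\log(M(0)/f)-\Lambda)_+$. The integral of
$\Phi_+(v')+\Phi_+(v_*')+\Phi_-(v)+\Phi_-(v_*)$
over the external collisions of $B_1$ is $o(1)$.
\end{lemma}

\begin{proof}
Recall that $B_1\le\eps^{-3}r^\gamma$, that $1\le M(0)\le\eps^{-4}$, and that $e^{-c\Lambda}$ is smaller than any power of $\eps$. By \eqref{eq:avg} and \eqref{eq:mass}, each particle has external collisions at rate at most $\eps^{-C}$. Since $f\Phi_-\le C\chi_1(fM(0)e^{-\Lambda})^{1/2}$, the claim for $\Phi_-$ follows from \eqref{eq:sqrt}.

Fix $p\ge1$ with $|\gamma|+1/p<2$. If $\sigma$ is uniformly distributed on $\Sp$, each outgoing speed has a density bounded by $2y/(r|v+v_*|)$, $y>0$. By H\"older's inequality,
\[
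\int_{\Sp}\big(\Phi_+(v')+\Phi_+(v_*')\big)\d\sigma\le C\Big(\frac1{r|v+v_*|}\int_0^\infty\Phi_+(y)^p\,y\d y\Big)^{1/p}.
\]
We have $\Phi_+^p\le C\chi_1(fe^{-\Lambda})^{1/2}$, and $\int_0^\infty\chi_1\sqrt f\,y\d y\le C$ by the Cauchy--Schwarz inequality. Since $\max\{r,|v+v_*|\}\ge a$, \eqref{eq:avg} shows that the average of $r^\gamma(r|v+v_*|)^{-1/p}$ is at most $Ca^{\gamma-2/p}$. By \eqref{eq:mass}, the terms with $\Phi_+$ contribute at most $\eps^{-C}e^{-\Lambda/(2p)}$.
\end{proof}

Let $\cD\ge0$ be the entropy dissipation of the internal collisions of $B_{\rm th}$. These collisions make the bulk of the core Maxwellian, but they do not control energy carried by a vanishing mass of faster particles. That energy is removed by $\nu$.

\begin{lemma}\label{lem:relax}
At every time in $[0,\tau]$,
\[
-\cD-\int\nu f\Psi\le\Big(CIe^{-\kappa N}-\frac{Ic_0}8\Big)\cH+o(1).
\]
\end{lemma}

\begin{proof}
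Fix $N$ and $\delta$. Consider a sequence $\eps\to0$ and a corresponding sequence of functions $f$ satisfying \eqref{eq:boot}. It suffices to prove the inequality along a subsequence, so we may assume that $m$, $T/T_0$, $c_0$, and $\cH$ converge. By \eqref{eq:dH} and \eqref{eq:nu}, $-\int\nu f\Psi\le\int\nu M\le CI$. We may therefore also assume that $\cD$ is bounded.

\smallskip
{\bf Step 1: the limit of the core.} Let $\cM_\vartheta$ be the centered Maxwellian of mass $1$ and temperature $\vartheta$, and set
\[
\hat f(u)=m^{-1}T^{3/2}(f\1_{|v|\le\vr})(\sqrt T\,u).
\]
Then $\int\hat f\to1$ and $\int\hat f|u|^2\le3$, and the entropy of $\hat f$ is bounded. Along a subsequence, $\hat f\rightharpoonup f_\infty$ weakly in $L^1$.

Let $\hat B=\min\{1,|u-u_*|^\gamma\}\pi_0$. Since $r_0\le\sqrt T$ and $\eps^{4|\gamma|/5}T^{\gamma/2}\to\infty$, for every $L$ we have
\begin{equation}\label{eq:D0}
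\int_{|u|^2+|u_*|^2\le L^2}\hat B\,(\hat f\hat f_*-\hat f'\hat f_*')\log\frac{\hat f\hat f_*}{\hat f'\hat f_*'}\d\sigma\d u_*\d u\longrightarrow0 .
\end{equation}
By the inequality $(x-y)^2\le(x+y)(x-y)\log(x/y)$ and the energy bound, $\int\hat B\,|\hat f\hat f_*-\hat f'\hat f_*'|\to0$, now over all collisions. Hence $f_\infty\otimes f_\infty$ is invariant under collisions with $\theta$ in an open interval. Any two points of a sphere are joined by finitely many steps with such angles, so it is invariant under all collisions. Thus $f_\infty$ is a Maxwellian \cite{CIP94}. As it is radial, $f_\infty=\cM_\vartheta$ for some $\vartheta\in(0,1]$.

The convergence is in fact strong. The gain term of $\hat B$ can be written as $\iint\Gamma(|u|,|u_*|)\hat f\hat f_*$. Here $\Gamma$ is a bounded measurable function with values in $L^1(\R^3)$, because the outgoing speed has a density. Approximating $\Gamma$ by simple functions, we see that the gain term converges in $L^1$; this is a special case of Lions' compactness theorem \cite{Lio94}. The loss term has the same limit in $L^1$, and the collision frequency converges pointwise to a positive function. So $\hat f$ converges locally in measure, and hence in $L^1$.

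Finally, fix $L$ and let $|u|\le L$. On the support of $\pi_0$, the maps $u_*\mapsto u'$ and $u_*\mapsto u_*'$ have Jacobians bounded below. Since $\hat f\to\cM_\vartheta$ in measure, there is $K_1$ such that the set of $(u_*,\sigma)$ with
\[
|u_*|\le1,\qquad\hat f_*\ge1/K_1,\qquad\hat f'\le K_1,\qquad\hat f_*'\le K_1
\]
eventually has $\hat B$-measure bounded below, uniformly in $u$. Then \eqref{eq:D0} shows that the integral of $\hat f\log\hat f$ over $\{|u|\le L,\ \hat f>K_2\}$ tends to zero, for some fixed $K_2$. Consequently,
\begin{equation}\label{eq:Hconv}
H(\hat f|\cM_1)\to H(\cM_\vartheta|\cM_1)\quad\text{in }L^1_{\rm loc}.
\end{equation}

\smallskip
{\bf Step 2: conclusion.} Since $\int Wf=3mT$, Step~1 gives $\int_{|v|\ge L\sqrt T}Wf\ge3mT(1-\vartheta-o(1))$ for every $L$. Using \eqref{eq:halo} and letting $L\to\infty$, we get
\[
1-\vartheta\le2\lim\cH\le2\sqrt\delta .
\]
Since $2\eps/\sqrt T$ is bounded, \eqref{eq:Hconv} implies, for $\delta$ small,
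\[
\int_{|v|\le2\eps}\se\le C(1-\vartheta)^2+o(1)\le\tfrac12\cH+o(1).
\]
Also, $\int_{|v|\ge\sqrt\eps}\se\le CN(\vr/\sqrt\eps)^{1/4}\,Y=o(1)$. The last bound in \eqref{eq:nu} now yields $\int\nu\se\ge\frac18Ic_0\cH-o(1)$.

On the other hand, $|\cM_\vartheta-\cM_1|\le C(1-\vartheta)(1+|u|^2)\cM_1$. The strong convergence of $\hat f$ and the first two bounds in \eqref{eq:nu} give
\[
\int\nu\chi(M-f)\le C(1-\vartheta)Ie^{-\kappa N}+o(1)\le CIe^{-\kappa N}\cH+o(1).
\]
The lemma follows, because $f\Psi=\se+\chi(f-M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:therm}]
We insert $\Psi$ in \eqref{eq:weak} and go through the kinds of collisions. The singular kernel contributes at most $\eps^3$, and the internal collisions of $B_1$ at most $-\cD$. In the external collisions of $B_1$, Lemma~\ref{lem:log} allows us, with a total error $o(1)$, to bound $\Psi$ above by $W/2T+\Lambda\chi$ at any outgoing particle, and below by $W/2T-\Lambda\chi$ at any incoming particle. By Lemma~\ref{lem:stray}, the stray collisions then contribute at most $o(1)$.

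In a hit of level $j$, we first consider the fast particle and the two outgoing ones. The function $\chi$ vanishes at the fast particle, and also at the outgoing ones unless $j\ge J-2$. Let $P_j=\vr^2(\vr/R_j)^{7/4}$. For $j\ge J-2$ we have $P_j/T\ge c\,\eps^{-4/5}\gg\Lambda$. By Lemma~\ref{lem:weight}, these three particles contribute at most $-P_j\sh_j/T$ if $j\ge1$. The levels $j\le0$ contribute $o(1)$ in total, by \eqref{eq:crude} and $P_j\le\eps^{9/4}$.

The slow particles contribute $-\int\nu f\Psi$ for the levels $j\le J_1$. For the other levels they contribute at most $-\frac1{2T}\int\nu^\sharp Wf+\Lambda\sum_{j>J_1}\sh_j$. With Lemma~\ref{lem:relax} we arrive at
\[
\dot\cH+\cP\le\Big(CIe^{-\kappa N}-\frac{Ic_0}8\Big)\cH+\Lambda\sum_{j>J_1}\sh_j+o(1),\qquad\cP=\frac1T\sum_{1\le j<J}P_j\sh_j+\frac1{2T}\int\nu^\sharp Wf .
\]
For $j>J_1$ we have $w_j\ge\Lambda^2$, so \eqref{eq:irr} gives $\Lambda\sum_{j>J_1}\int_0^\tau\sh_j=o(1)$. Gr\"onwall's lemma now gives \eqref{eq:Hbound}, and also $\int_0^\tau\cP\le C_N\delta+o(1)$.

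The same decomposition with $W$ in place of $\Psi$ gives $|\dot E+\int\nu Wf|\le CT\cP+o(\eps^2)$. This implies \eqref{eq:energy} if $\delta$ is small.
\end{proof}

\section{Proof of cooling}\label{sec:cool}

We now show that the core cools in bounded time with little loss of mass, and that the shell of level $0$ is built in the process.

\begin{proposition}\label{prop:cool}
\begin{itemize}
\item[(i)] The total number of hits is at most $\mu/5$.
\item[(ii)] We have $u_j\ge u_*q^{-j-1}$ on $[0,\tau]$ for $-j_1\le j\le-1$, and $\tau<\tau_*$.
\item[(iii)] If $T(\tau)=T_0/2$, then $\int_0^\tau u_0\d t\ge1/150$ and $u_0(\tau)\ge u_*q^{-3/2}$.
\end{itemize}
\end{proposition}

The proof rests on a system of differential inequalities for the shells.

\begin{lemma}\label{lem:chain}
Fix $j_0\in\mathbb N$. If $N$ is large, then for $-j_0\le j\le0$ we have
\begin{equation}\label{eq:nc}
\tfrac12\omega^jc_j-CN^{-3}\le\sn_j\le3\omega^jc_j+CN^{-3}
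\end{equation}
and
\begin{equation}\label{eq:chain}
\dot u_j\ge\omega^j\big((1-\mu)u_{j-1}-(1+\mu)u_j\big)-\1_{j=0}\,N\sk_0-N^{-1}.
\end{equation}
Moreover, the splitting hits of level $j\le0$ contribute at most $4T_0\sum_{j\le0}\sn_j+CN^{-3}T_0$ to $\int\nu Wf$.
\end{lemma}

\begin{proof}
We may disregard the splitting hits with $a_*>N^{-3/8}\eps$. Indeed, by \eqref{eq:tail}, \eqref{eq:crude}, and Lemma~\ref{lem:rates}(i), their rate is $O(N^{-3})$ and they contribute $O(N^{-3}T_0)$ to $\int\nu Wf$. The remaining slow particles have mass $m+O(N^{-3})$ and energy at most $3mT$.

Consider such a slow particle and a fast particle of level $j\le0$, and put $y=N^{1/4}x_j(a)$. Then $N^{1/4}x_j(r)=y+O(N^{-1/8})$. Let $\simeq$ denote equality up to a factor $1+O(N^{-1/8})$ and an additive error $O(N^{-3})$. The additive error accounts for the cut-off $\xi_0$. We have
\[
\omega^{-j}\int_{\Sp}B_{\rm sp}\d\sigma\simeq\sech y,\qquad\psi(x_j(a))\simeq e^{-|y|}.
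\]
Since $e^{-|y|}\le\sech y\le2e^{-|y|}$, this gives \eqref{eq:nc}. It also gives the last claim of the lemma, because $\sech y$ does not depend on the slow particle and $3T\le3.3\,T_0$.

By Lemma~\ref{lem:geom}(ii), the two outgoing particles add $\simeq1+e^{-2|y|}$ to the weight that defines $c_{j+1}$. Now
\[
(1+e^{-2|y|})\sech y=2e^{-|y|}.
\]
Thus the splitting hits of level $j-1$ increase $c_j$ at a rate of at least $2(1-\mu)\omega^{j-1}c_{j-1}-CN^{-3}$. The splitting hits of level $j$ decrease it at a rate of at most $(1+\mu)\omega^jc_j+CN^{-3}$, and the evaporating ones at a rate of at most $\sk_j$. The hits in which a particle of this shell is the slow one have rate $o(1)$. We multiply by $N(\omega/2)^j$ and use Lemma~\ref{lem:rates}(ii) to obtain \eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cool}]
{\bf Step 1: upper bounds for the shells.} A hit counted by $\sk_0+\sk_1$ with $a_*\le\vr$ removes the energy $a_*^2\ge0.49\,\eps^2$ from the core. Since $E(0)\le1.52\,\eps^2/N$, \eqref{eq:energy} and Lemma~\ref{lem:rates}(i) give
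\begin{equation}\label{eq:K}
\int_0^\tau(\sk_0+\sk_1)\d t\le\frac4N .
\end{equation}
By \eqref{eq:balance} and \eqref{eq:nc}, it follows that $\int_0^\tau u_0\le5$.

By \eqref{eq:chain}, $\dot u_j+2\omega^ju_j\ge\frac12\omega^ju_{j-1}-\1_{j=0}N\sk_0-N^{-1}$. We apply Duhamel's formula and integrate in time. For $0<h\le t\le\tau$ and $N$ large, we find
\begin{equation}\label{eq:back}
\frac{1-e^{-2\omega^jh}}4\int_0^{t-h}u_{j-1}\le\int_0^tu_j+3,\qquad-j_0\le j\le0 .
\end{equation}
We iterate this with $h/j_0$ in place of $h$. The result is $\int_0^{(\tau-h)_+}u_j\le C_{j_0,h}$ for $-j_0\le j\le0$. Together with \eqref{eq:crude} and \eqref{eq:nc}, this gives
\[
\sum_{j\le0}\int_0^\tau\sn_j\d t\le C\omega^{-j_0/2}+Ch+\frac{C_{j_0,h}}N\le\frac\mu{10},
\]
if we choose first $j_0\ge j_1$ large and $h$ small, and then $N$ large. Claim (i) follows from this estimate, \eqref{eq:split}, \eqref{eq:K}, Lemma~\ref{lem:rates}(ii), and Lemma~\ref{lem:Z}.

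\smallskip
{\bf Step 2: lower bounds for the old shells.} By \eqref{eq:chain} and \eqref{eq:const}, we have
\[
u_j\ge u_*q^{-j-1/2}-C/N\quad\text{on }[0,\tau]
\]
for $j=-j_1$. Since $(1-\mu)q\ge1+\mu$, \eqref{eq:chain} passes this bound from $j-1$ to $j$, up to $j=-1$. This proves the first part of (ii), and in particular $u_{-1}\ge u_*$. If $\tau\ge1$, then \eqref{eq:back} with $j=0$ and $h=1$ gives $(\tau-1)u_*\le50$. Hence $\tau<\tau_*$.

\smallskip
{\bf Step 3: the new shell.} Assume that $T(\tau)=T_0/2$, and let $\bar t$ be the last time at which $T=T_0/1.6$. On $[\bar t,\tau]$ we have $\sk_0\le e^{-2\kappa N}$. By \eqref{eq:energy},
\[
\int_{\bar t}^\tau\!\!\int\nu Wf\ge3T_0\Big(\frac{2^{-\mu}}{1.6}-\frac{2^\mu}2\Big)-e^{-N}T_0\ge0.37\,T_0 .
\]
Let us see which hits are responsible for this loss of energy. The splitting hits of level $j\le0$ contribute at most $\mu T_0$, by Lemma~\ref{lem:chain} and Step~1. The hits with $a_*>2\eps$ contribute at most $e^{-N}T_0$, by \eqref{eq:tail} and $\nu\le CI$. Every other hit removes at most $4\eps^2=8NT_0$. Among these, the ones not counted by $\sk_1$ number at most $Ce^{-\kappa N/2}$ during $[\bar t,\tau]$. Therefore
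\[
\int_{\bar t}^\tau\sk_1\d t\ge\frac1{24N}.
\]
By \eqref{eq:balance} and \eqref{eq:nc}, we conclude that $\int_{\bar t}^\tau u_0\ge1/150$.

On $[\bar t,\tau]$, \eqref{eq:chain} gives $\dot u_0\ge(1-\mu)u_*-(1+\mu)u_0-2/N$. If $\tau-\bar t\ge\tau_1$, then \eqref{eq:const} yields
\[
u_0(\tau)\ge u_*q^{-1}(1-e^{-\tau_1})-2/N\ge u_*q^{-3/2}.
\]
If $\tau-\bar t<\tau_1$, then $u_0\ge1/(150\tau_1)$ at some time in $[\bar t,\tau]$. In this case
\[
u_0(\tau)\ge\frac{e^{-2\tau_1}}{150\,\tau_1}-\frac2N\ge u_* .\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{sec:main}

\subsection{Passing to the next scale}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
{\bf Step 1: the temperature is halved.} We check that all the inequalities in \eqref{eq:boot}, except $T\ge T_0/2$, are strict at time $\tau$.

A hit changes $m$ by at most $2$, so $|m-1|\le2\mu/5+o(1)$ by Proposition~\ref{prop:cool}(i). By \eqref{eq:energy}, $E\le E(0)+e^{-N}T_0$, and hence $T<1.1\,T_0$. By \eqref{eq:Hbound}, $\cH\le C_N\delta+o(1)<\sqrt\delta$. The bounds for $Y$ and $Z$ are in Lemmas~\ref{lem:weight} and~\ref{lem:Z}.

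A hit of level $j$ increases $U$ by at most $3\cdot2^{2\mu j}$. Proposition~\ref{prop:cool}(i) for $j\le1$ and \eqref{eq:irr} for $j\ge2$ give $U\le2/\mu+1$. The number of external collisions of $B_1$ is at most $1$. Thus Lemmas~\ref{lem:singular} and~\ref{lem:log} give $S\le\Lambda^2+C\Lambda$.

Since $\tau<\tau_*$, the maximality of $\tau$ forces $T(\tau)=T_0/2$. So Proposition~\ref{prop:cool}(iii) applies, and \eqref{eq:Hbound} improves to
\begin{equation}\label{eq:Hend}
\cH(\tau)\le\delta\exp\Big(CIe^{-\kappa N}-\frac I{1200N}\Big)+o(1)\le e^{-N}\delta .
\end{equation}
By \eqref{eq:halo} and \eqref{eq:mass}, at time $\tau$ we then have
\begin{equation}\label{eq:edge}
\int_{|v|\ge\vr/2}Wf\le Ce^{-N}\delta\,T_0,\qquad\int_{\vr/2\le|v|\le2\vr}f\le C\eps^{4/5}.
\end{equation}

\smallskip
{\bf Step 2: the rescaled function is admissible.} All quantities are now evaluated at time $\tau$. Put $\tilde m=\int\chi(v/\ell)f$. By \eqref{eq:edge}, $\tilde m=m+o(1)$, so $\tilde m\in[2^{-\mu},2^\mu]$. Let $\tilde f=\tilde m^{-1}\ell^3f(\tau,\ell\,\cdot)$, which has core mass $1$. We mark its other functionals with a tilde. For any weight, $\int\varphi\tilde f=\tilde m^{-1}\int\varphi(v/\ell)f$, so level $j$ for $\tilde f$ is level $j+1$ for $f$.

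The weight $\ell^2W(v/\ell)$ equals $W$ for $|v|\le\ell\vr$, and is at most $CW$ everywhere. By \eqref{eq:edge}, $\tilde T=T_0(1+O(\delta))$.

To estimate $\tilde\cH$, we use the minimality property stated after \eqref{eq:H}, with the rescaled $M$ as a competitor. Since $\chi(v/\ell)\le\chi(v)$, \eqref{eq:Hend} and \eqref{eq:edge} give $\tilde\cH\le Ce^{-N}\delta+o(1)\le\delta$.

For $|v|\ge1.1\vr$ we have $V_{3/2}(v/\ell)=2^{-3/4}V_{3/2}(v)$, and the weight of $U$ is multiplied by $2^{-2\mu}$. Moreover, $w_j\le2^{-2\mu}w_{j+1}$ and $w_1z_1+g_1\le w_1\zeta_1$. The speeds between $\ell\vr$ and $1.1\vr$ are handled by \eqref{eq:edge}. We obtain
\begin{gather*}
\tilde Y\le2^{\mu-3/4}\,Y+C\delta\le1,\qquad\tilde Z+\tilde G\le2^{-\mu}Z+o(1)\le e^{-\kappa N},\\
\tilde U\le2^{-\mu}(2/\mu+1)+o(1)\le2/\mu .
\end{gather*}

Next, $\chi_1(v/\ell)\le2^{-7/8}\chi_1(v)+\1_{|v|\le\vr}$. The bound on $\cH$ gives $\int_{|v|\le\vr}f(\log f)_+\le C\Lambda$. Using $\ell^3/\tilde m\le1$ and \eqref{eq:sqrt}, we find
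\[
\tilde S\le2^{\mu-7/8}(\Lambda^2+C\Lambda)+C\Lambda\le\Lambda^2 .
\]

Finally, Proposition~\ref{prop:cool} gives $u_j\ge u_*q^{-j-3/2}$ for $-j_1\le j\le0$. Hence, for $-j_1\le j\le-1$,
\[
\tilde u_j=\tilde m^{-1}q^3u_{j+1}\ge2^{-\mu}q^{1/2}u_*q^{-j}\ge u_*q^{-j}.\qedhere
\]
\end{proof}

\subsection{Blow-up}

It remains to iterate Proposition~\ref{prop:step} and remove the truncation. From here on the kernel is fixed, and constants may depend on it and on $f_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work with the kernel \eqref{eq:kernel}. Dividing it by $\lambda$ only multiplies all times by $\lambda<1$.

\smallskip
{\bf Step 1: the initial datum.} Let $\bar f$ be the sum of the centered Maxwellian of temperature $T_0$, normalized so that $\int\chi\bar f=1$, and of smooth radial functions $\phi_j\ge0$, $-j_1\le j\le-1$. We take $\phi_j$ supported in $\{|x_j(|v|)|\le1/N\}$ and of mass $2u_*q^{-j}(2/\omega)^j/N$. For $\bar f$, the quantities $T/T_0-1$, $\cH$, $Y$, $Z$, $G$ are $o(1)$. Also $U\le C/N$, $S\le C|\log\eps|$, and $u_j\ge\frac32u_*q^{-j}$. We may thus assume that the parameters were chosen so that $\bar f$ satisfies all the inequalities of Definition~\ref{def:adm} strictly.

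For a large integer $n_0$, put $R=R_{n_0}$ and
\[
f_0(v)=F(v)+R^{2\mu-3}\bar f(v/R).
\]
Then $\int|f_0-F|\la v\ra^2\to0$ as $n_0\to\infty$. Moreover, $R^{3-2\mu}f_0(R\,\cdot)=\bar f+R^{3-2\mu}F(R\,\cdot)$, and the last term tends to zero uniformly and in $L^1(\la v\ra^{-4\mu}\d v)$. For $n_0$ large, this function is therefore admissible after division by its core mass, which is at least $1$.

\smallskip
{\bf Step 2: concentration.} Let $f^K$ be the truncated solution with parameters $K$ and $r_0=1/K$ and with datum $f_0$. Using \eqref{eq:scaling}, we can apply Proposition~\ref{prop:step} at the scales $R_{n_0},R_{n_0+1},\dots,R_n$, as long as $KR_n\ge\eps^{-2}$. We obtain times $0=t_{n_0}^K\le t_{n_0+1}^K\le\cdots$ with
\[
t_{n+1}^K-t_n^K\le\tau_*(2^\mu/\omega)^n,\qquad\int_{|v|\le R_n}f^K(t_n^K)\ge2^{-\mu n}\ge R_n^\alpha .
\]
Since $2^\mu<\omega$, all these times are at most $\eta$ if $n_0$ is large.

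We let $K\to\infty$ as in \cite{Vil98}. The mass and the energy of $f^K$ are constant, and its entropy does not increase. For $\varphi=\la v\ra^p$ with $p\ge2$, the integral in $\sigma$ in \eqref{eq:weak} is at most
\[
Cr^{\gamma+2}(\la v\ra+\la v_*\ra)^{p-2}\le C(\la v\ra^p+\la v_*\ra^p).
\]
So all moments are bounded on bounded time intervals, uniformly in $K$. For $\varphi\in C^2_b$, the same integral is at most $Cr^{\gamma+2}$ and converges locally uniformly as $K\to\infty$. By the Dunford--Pettis and Arzel\`a--Ascoli theorems, a subsequence converges weakly in $L^1$, locally uniformly in time, to a radial weak solution $f$. It conserves mass and energy, and hence it satisfies (i).

Along a further subsequence, $t_n^K\to t_n$ for every $n$. Then \eqref{eq:conc} holds, and we set $t_*=\lim t_n\le\eta$. By H\"older's inequality, $\|f(t_n)\|_{L^p}\ge cR_n^{\alpha-3(1-1/p)}\to\infty$ for $p>3/(3-\alpha)$.

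\smallskip
{\bf Step 3: boundedness for small times.} Let $X(t)=\|f^K(t)\|_\infty$. The change of variables in \eqref{eq:adj} applies also to $B_1$, which is supported in $\theta\le2\pi/3$. It shows that the gain term of $B_1$ is at most $CX(f^K*|\cdot|^\gamma)$. For the other part of the kernel we use \eqref{eq:adj} and $|\cL^*1|\le Cr^\gamma$. Since $f^K*|\cdot|^\gamma\le C(1+X)$, we obtain
\[
\partial_tf^K\le C_K(X-f^K)+CX(1+X),
\]
with $C$ independent of $K$. By Duhamel's formula and comparison, $X$ lies below the solution of $\dot X=CX(1+X)$ with the same initial value. So $f$ is bounded for small times, and $t_*>0$. The $L^p$ norm is weakly lower semicontinuous, so Step~2 gives $\sup_{t<t_*}\|f(t)\|_{L^p}=\infty$. This proves (ii).

\smallskip
{\bf Step 4: classical solutions.} Let $\bar g$ be a classical solution on $[0,t']$ with datum $f_0$, and let $Q^K$ be the truncated operator. We claim that
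\begin{equation}\label{eq:stab}
\|Q^K(w,\bar g)\|_{L^1}\le C\|w\|_{L^1}\qquad\text{for all }w\in L^1,
\end{equation}
with $C$ independent of $K$. For $B_1$, this holds because $|\bar g|*|\cdot|^\gamma$ is bounded. For the singular part, we have to bound $\cL^*\bar g(\cdot,v_*)$ in $L^1$, uniformly in $v_*$. By Taylor's formula, the angles $\theta\le1/\la r\ra$ contribute at most $C\la v\ra^{-4}r^\gamma\la r\ra^{2s}$. For larger angles we estimate the two terms in \eqref{eq:adj} separately, undoing the change of variables in the first one. In total we get $C\int\la v\ra^{-4}r^\gamma\la r\ra^{2s}\d v\le C$, which proves \eqref{eq:stab}. The same bounds and dominated convergence show that $(Q^K-Q)(\bar g,\bar g)\to0$ in $L^1([0,t']\times\R^3)$.

The difference $w=f^K-\bar g$ solves
\[
\partial_tw=Q^K(f^K,w)+Q^K(w,\bar g)+(Q^K-Q)(\bar g,\bar g),\qquad w(0)=0 .
\]
Since $f^K\ge0$, we have $\int Q^K(f^K,w)\operatorname{sgn}w\le0$. By \eqref{eq:stab} and Gr\"onwall's lemma, $f^K(t)\to\bar g(t)$ in $L^1$ for $t\le t'$. Hence $f=\bar g$ on $[0,t']$, and (ii) implies $t'<t_*$. This proves (iii).
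\end{proof}

\end{document}
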